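\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{On stability of traveling waves for monostable integro-differential systems without the KPP condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that all step-like solutions of a monostable cooperative system with diffusion and jumps approach each other up to a shift in time, in an arbitrary time-independent medium on the line.
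In periodic and homogeneous media this gives convergence to the traveling wave with the minimal speed.
No KPP condition, branching structure or linear determinacy is assumed, so pulled and pushed fronts are treated together.
The proof turns the time lag between two solutions into a martingale along a Markov chain, and shows that paths carrying different lags cannot cross.
\end{abstract}

\section{Introduction}

Kolmogorov, Petrovskii and Piskunov \cite{KPP} showed that the solution of $\partial_tu=\partial_x^2u+f(u)$ issued from a step function takes the shape of the slowest traveling wave.
For scalar diffusion equations their argument extends to general monostable reactions, because the number of intersections of two solutions cannot increase \cite{AHR,DGM,Uch}.
This principle fails when particles jump, and also when the equation has several components.
Tkachov \cite{Tka} recovered the convergence for integro-differential equations by means of branching Markov processes, with the aim of showing that this long-time behaviour is universal.
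His approach needs a reaction generated by a branching law, hence concave, and a homogeneous medium.
We show that stability depends on neither, and that it holds for systems.

Let $N\ge1$. We consider
\begin{equation}\label{eq:main}
\partial_tv_i=\cL_iv_i+F_i(x,v),\qquad x\in\R,\quad i=1,\dots,N,
\end{equation}
where
\[
\cL_i\varphi(x)=d_i\varphi''(x)+\mu_i\varphi'(x)+\int\big(\varphi(x+y)-\varphi(x)\big)\,\nu_i(dy),
\]
$d_i>0$, $\mu_i\in\R$, and $\nu_i$ is a finite measure on $[-R,R]$, possibly zero.
The operators $\cL_i$ may all be different.
A \emph{solution} is a mild solution with values in $[0,1]^N$.
We view it as a function of $t$ and $\xi=(x,i)\in E=\R\times\{1,\dots,N\}$.
A function of $x$ alone is identified with a function on $E$ that does not depend on $i$.

The first assumption says that the system is cooperative and irreducible.
Let $G$ be the adjacency matrix of a strongly connected directed graph on $\{1,\dots,N\}$ without loops ($G=0$ if $N=1$).
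We assume that $F$ is Borel in $x$ and $C^2$ in $v\in[0,1]^N$, that its first and second derivatives in $v$ are bounded, and that for some $\delta>0$ and all $i\ne j$,
\begin{equation}\tag{A1}\label{A1}
F(x,0)=F(x,1)=0,\qquad \partial_jF_i\ge\delta\ \text{ if }G_{ij}=1,\qquad \partial_jF_i=0\ \text{ if }G_{ij}=0 .
\end{equation}
Then \eqref{eq:main} defines an order-preserving semigroup $Q_t$.
Denote by $S_t$ and $\bar S_t$ its linearizations at $0$ and at $1$.
The remaining assumptions say that \eqref{eq:main} is monostable, uniformly in space:
\begin{gather}
\text{for some }T>0,\quad \inf\{S_T\1_I(x,i):\ I\text{ a unit interval},\ x\in I,\ i\le N\}>1;\tag{A2}\label{A2}\\
\text{for some }T>0,\quad \|\bar S_T1\|_\infty<1;\tag{A3}\label{A3}\\
\text{for every constant }\kappa\in(0,1),\quad \|1-Q_t\kappa\|_\infty\to0\ \text{ as }t\to\infty.\tag{A4}\label{A4}
\end{gather}
Explicit sufficient conditions are given in Section~\ref{sec:ex}.
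Nothing else is required of the dependence of $F$ on $x$.

We call a solution $v$ \emph{step-like} if $\liminf_{x\to-\infty}\min_iv_i(0,x)>0$, and $v(0,x)=O(e^{-\la x})$ as $x\to+\infty$ for every $\la>0$.
The solution with the datum $\1_{(-\infty,0]}$ is an example.

\begin{thm}\label{thm:main}
Let \eqref{A1}--\eqref{A4} hold.
\begin{enumerate}
\item For any two step-like solutions $v$ and $\tilde v$ there is $s\in\R$ such that
\begin{equation}\label{eq:sync}
\lim_{t\to\infty}\|v(t+s,\cdot)-\tilde v(t,\cdot)\|_\infty=0 .
\end{equation}
\item Let $F$ be $p$-periodic in $x$. Then there are $c_*>0$, a function $\theta(t)=t+o(t)$, and a solution $U$ defined for all $t\in\R$ with
\[
U(t+p/c_*,x+p)=U(t,x),\qquad U(t,-\infty)=1,\qquad U(t,+\infty)=0,
\]
such that every step-like solution $v$ satisfies, for some $s\in\R$,
\begin{equation}\label{eq:stab}
\lim_{t\to\infty}\|v(t,\cdot)-U(\theta(t)+s,\cdot)\|_\infty=0 .
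\end{equation}
The speed $c_*$ is minimal: if a solution tends to $1$ as $x-c't\to-\infty$ and to $0$ as $x-c't\to+\infty$, then $c'\ge c_*$.
\item If $F$ does not depend on $x$, then $U(t,x)=\phi(x-c_*t)$ with a decreasing profile $\phi$.
\end{enumerate}
\end{thm}

For homogeneous systems, \eqref{A2}--\eqref{A4} reduce to the usual conditions on the reaction.

\begin{cor}\label{cor:hom}
Let $F=F(v)$ satisfy \eqref{A1} and have no zeros in $[0,1]^N$ other than $0$ and $1$.
Let the principal eigenvalue of $F'(0)$ be positive, and that of $F'(1)$ negative.
Then there are a traveling wave $\phi(x-c_*t)$ with the minimal speed and a function $X(t)=c_*t+o(t)$ such that, for every step-like solution $v$ and some $x_0=x_0(v)$,
\[
\lim_{t\to\infty}\ \sup_{x\in\R}|v(t,x+X(t)+x_0)-\phi(x)|=0 .
\]
\end{cor}

\section{Discussion}

For the scalar diffusion equation with a homogeneous reaction, Corollary~\ref{cor:hom} is classical; see \cite{Bra,KPP,Uch}, and \cite{Rot} for pushed fronts.
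Intersection arguments also give convergence in periodic media \cite{DGM,Gil}, critical waves in general media \cite{Nad}, and limit theorems for inhomogeneous branching diffusions \cite{LS}.
With jumps, homogeneous scalar equations of KPP type were treated in \cite{Tka}, through A\"id\'ekon's theorem \cite{Aid}, and by analytic methods in \cite{Gra,Roq}.

For cooperative systems, traveling waves exist and the slowest one moves at the spreading speed \cite{LWL,LZ,VVV}.
Stability theorems for waves under decay or spectral hypotheses can be found in \cite{VVV}.
Avery and Scheel \cite{AS} proved selection of pulled fronts without a comparison principle, for an open set of data and under spectral assumptions.
We know of no earlier result giving convergence from all step-like data for general monostable cooperative systems.
Corollary~\ref{cor:hom} does so without deciding whether $c_*$ is the linear speed, and without any information on the tail of $\phi$.

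In a general medium there may be no front of bounded width \cite{NRRZ}, so \eqref{eq:sync} is the natural form of stability.
Convergence up to a time shift is known for scalar ignition reactions \cite{MNRR,Zla}, where the state ahead of the front is not unstable.

Several ingredients of the proof have known origins.
Lemma~\ref{lem:upper} is a correction of Fife--McLeod type \cite{FM}.
Harnack inequalities at equal times were used for fronts in \cite{BHR}.
Comparing solutions far ahead of the front, where the equation is almost linear (Lemma~\ref{lem:far}), is an idea from \cite{CDO,CD}; there it is combined with the intersection principle.
Uniqueness of the wave uses the sliding method \cite{BN}.
Our replacement for the intersection principle is Proposition~\ref{prop:curve}.

We do not compute $\theta(t)-t$, which already for scalar equations depends on the type of the front \cite{AHR,Bra,Rot}.
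We need $d_i>0$ and bounded jumps, so the pure-jump examples of \cite{Tka} are not included.
The uniform bound in \eqref{A1} excludes couplings that vanish at an equilibrium, as in the Lotka--Volterra competition system.

\section{Examples}\label{sec:ex}

\begin{prop}\label{prop:ex}
Let $F^0$ satisfy the hypotheses of Corollary~\ref{cor:hom}.
After a suitable constant is added to all $\mu_i$, conditions \eqref{A2}--\eqref{A4} hold for every $F\ge F^0$ that satisfies \eqref{A1}.
The constant is zero if all $\cL_i$ are centered, that is, $\mu_i+\int y\,\nu_i(dy)=0$.
\end{prop}

The proof is in the appendix.
Adding a constant to all $\mu_i$ amounts to passing to a moving frame.
Hence Corollary~\ref{cor:hom} follows from Theorem~\ref{thm:main}.

\begin{exmp}[Pulled and pushed zones]
Let $N=1$, let $\cL_1$ be centered, and let
\[
F(x,v)=r(x)\,v(1-v)(1+a(x)v),
\]
where $r$ and $a$ are bounded Borel functions with $\inf r>0$ and $a\ge0$.
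For constant coefficients and no jumps, the minimal front is pushed if $a>2$ and has the linear speed otherwise \cite{HR}.
Theorem~\ref{thm:main} allows the two regimes to alternate in any way.
\end{exmp}

\begin{exmp}[An epidemic model]
The system
\[
\partial_tv_1=\cL_1v_1-v_1+v_2,\qquad \partial_tv_2=\cL_2v_2-v_2+g(v_1)
\]
goes back to \cite{CM}.
Corollary~\ref{cor:hom} applies if $g\in C^2[0,1]$, $g'>0$, $g(0)=0$, $g(1)=1$, $g(r)>r$ on $(0,1)$, and $g'(0)>1>g'(1)$.
Concavity of $g$ is not needed.
\end{exmp}

\begin{exmp}[Multitype branching]
A particle of type $i$ moves with a centered generator $\cL_i$, splits in two at a bounded rate $r_i(x)\ge r_0>0$, and turns into type $j$ at rate $m_{ij}>0$.
The probability that the left-most particle lies in $(-\infty,0]$ at time $t$, as a function of the starting point, is a step-like solution of \eqref{eq:main} with $F_i=r_i(x)v_i(1-v_i)+\sum_jm_{ij}(v_j-v_i)$.
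This is a multitype, inhomogeneous form of the S-equation of \cite{Tka}.
Theorem~\ref{thm:main} applies by Proposition~\ref{prop:ex}.
\end{exmp}

\section{Related linear equations}

From now on \eqref{A1}--\eqref{A4} are assumed, and $C$, $c$ denote positive constants that may change from line to line.
We write $z=(t,\xi)=(t,x,i)$ and $z'=(t',\xi')=(t',x',i')$.
Distances ignore the types $i$, $i'$.

Let $\Lambda\ge\delta$ bound the first derivatives of $F$.
A Borel matrix $q(t,x)$ is \emph{admissible} if $|q_{ij}|\le\Lambda$, $q_{ij}\ge\delta$ when $G_{ij}=1$, and $q_{ij}=0$ for the other $i\ne j$.
Let $A_{t,s}$ be the positive kernel on $E$ that carries $w(s)$ to $w(t)$ for the equation
\begin{equation}\label{eq:lin}
\partial_tw=\cL w+qw .
\end{equation}
The difference of two solutions $v$, $\tilde v$ of \eqref{eq:main} solves \eqref{eq:lin} with the admissible matrix
\[
q^{v,\tilde v}=\int_0^1F'(x,rv+(1-r)\tilde v)\,dr .
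\]
In particular, $v$ and $1-v$ solve such equations.
Put $P_t=e^{t(\cL+G)}$ and $\cM=\mathrm{Id}+G$.
By \eqref{A1}, changing $v$ by a function $w$ changes the $i$-th row of $q^{v,\tilde v}$ by at most $C(\cM|w|)_i$.

Let $\mathsf X$ be the Markov process on $E$ that moves with the generator $\cL_i$ while its type is $i$, and changes type along each edge of the graph at rate $1$.
For bounded solutions of \eqref{eq:lin} and bounded stopping times $\rho$ we have the Feynman--Kac formula
\begin{equation}\label{eq:FK}
w(t,\xi)=\E_\xi\big[W_\rho\,w(t-\rho,\mathsf X_\rho)\big].
\end{equation}
Here $W_\rho$ is the exponential of the integral of $q_{ii}+\sum_jG_{ij}$ along the path $r\mapsto(t-r,\mathsf X_r)$, multiplied by $q_{ij}$ at each change of type $i\to j$.

We use three standard facts, all uniform in $q$.
First, for every $\la\in\R$ there is $\psi(\la)$ with
\begin{equation}\label{eq:exp}
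A_{t,s}e^{-\la x}\le e^{\psi(\la)(t-s)}e^{-\la x}.
\end{equation}
Second, $P_t$ has a density that is bounded below when $t>0$ and $x-x'$ range over compact sets.
Third, if $|w|\le1$ on a rectangle, then $w$ is H\"older continuous at points whose distance from the bottom and the sides is at least $R+1$.
This is the interior estimate for the heat equation with a bounded right-hand side.

\begin{lem}\label{lem:kernel}
For every $L\ge1$ there is $C$ such that the following holds for all admissible $q$.
\begin{enumerate}
\item For $0\le t\le L$, we have $C^{-1}P_t\le A_{s+t,s}\le CP_t$ and $\int_0^tP_{t-r}\cM P_r\,dr\le CP_t$.
\item \emph{(Harnack inequality.)} If $w\ge0$ is a bounded solution of \eqref{eq:lin} on $[t-1,t']$, where $1/L\le t'-t\le L$, and $|x-x'|\le L$, then $w(z)\le Cw(z')$.
\end{enumerate}
\end{lem}

The proof is in the appendix.

\begin{lem}\label{lem:quad}
Let $0\le w\le1$ solve \eqref{eq:lin} with an admissible matrix $q'$.
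Let $q$ be admissible, with $|q_{ij}-q'_{ij}|\le C(\cM w)_i$.
Then the kernel $A$ of $q$ satisfies, for $0\le t-s\le L$,
\[
|w(t)-A_{t,s}w(s)|\le C_L\,A_{t,s}\big(w(s)^2\big).
\]
In particular, $|Q_tg-S_tg|\le C_LS_t(g^2)$ for $t\le L$.
\end{lem}

\begin{proof}
The difference equals $\int_s^tA_{t,r}(q'-q)w(r)\,dr$, and $|(q'-q)w|\le C\cM(w^2)$.
By the Cauchy--Schwarz inequality, $w(r)^2\le CP_{r-s}(w(s)^2)$.
Now apply Lemma~\ref{lem:kernel}(1).
\end{proof}

We also need a version of \eqref{eq:FK} with bounded steps.
Fix $T\ge1$ and $\ell\ge3$.
Let $\rho$ be the minimum of the exit time of $\mathsf X$ from $(x-\ell,x+\ell)$ and an independent time, uniform on $[T,2T]$.
Put
\[
B(z,dz')=\E_\xi\big[W_\rho;\ (t-\rho,\mathsf X_\rho)\in dz'\big].
\]
Then $Bw=w$ for solutions of \eqref{eq:lin}.
The measure $B(z,\cdot)$ has bounded mass and lives on $\{0\le t-t'\le2T,\ |x-x'|\le\ell+R\}$.
Let $\bar B$ be this kernel for $q=F'(x,1)$.

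\begin{lem}\label{lem:stable}
Given $\eps>0$, one can choose $T$ and $\ell$ so that $\bar S_T1\le\eps$ and $\bar B1\le\eps$.
Fix them.
Let $v$, $\tilde v$ be solutions on $[t-2T-1,t]$, and let $q=q^{v_1,v_2}$ with $v_1,v_2\ge\min(v,\tilde v)$.
As $v(z),\tilde v(z)\to1$, the total variation distances from $A_{t,t-T}(\xi,\cdot)$ to $\bar S_T(\xi,\cdot)$ and from $B(z,\cdot)$ to $\bar B(z,\cdot)$ tend to zero uniformly.
\end{lem}

\begin{proof}
By \eqref{A3}, $\|\bar S_r1\|_\infty\to0$.
For fixed $T$, the weight of the paths that exit before time $2T$ tends to zero as $\ell\to\infty$.
This proves the first claim.
By the Harnack inequality, $1-v$ and $1-\tilde v$ tend to zero uniformly on $[t-2T,t-1/L]\times[x-L,x+L]$, for every $L$.
So does $q-F'(\cdot,1)$.
The second claim follows from \eqref{eq:FK} by dominated convergence.
\end{proof}

\section{Some properties of solutions}

Write $v^{[s]}(t,\xi)=v(t+s,\xi)$ and $e_\la(x)=\min\{1,e^{-\la x}\}$.

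\begin{lem}\label{lem:grow}
For every $L\ge1$ there is $K$ such that every solution $v$ defined from time $t-1$ on satisfies
\[
v(z')\ge\min\{1-1/L,\ Lv(z)\}\qquad\text{if } t'\ge t+K,\ |x-x'|\le L .
\]
\end{lem}

\begin{proof}
Iterating \eqref{A2}, we find $T_0$ with $S_{T_0}\1_I\ge3\cdot\1_I$ for all unit intervals $I$.
By Lemma~\ref{lem:quad}, there is $\kappa_0\in(0,1)$ such that $Q_{T_0}(\kappa\1_I)\ge2\kappa\1_I$ for $\kappa\le\kappa_0$.
Let $I'=[x-L',x+L']$ with $L'\ge L$.
By the Harnack inequality, $v\ge cv(z)$ on $[t+1,t+1+T_0]\times I'$.
Therefore $v\ge\min\{\kappa_0,2^ncv(z)\}$ on $I'$ at all times after $t+1+nT_0$.
This settles the case $Lv(z)\le\kappa_0$.
In the other case, $v\ge\kappa_0$ on $I'$ at all times after a bounded delay.
By \eqref{A4}, $Q_{T_1}\kappa_0\ge1-1/(2L)$ for some $T_1$.
By \eqref{eq:exp}, $Q_{T_1}(\kappa_0\1_{I'})\ge1-1/L$ on $[x-L,x+L]$ if $L'$ is large.
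\end{proof}

Since $Q_1(\kappa e_\la)\ge ce_\la$, the lemma shows that for all $\kappa\in(0,1]$ and $L$,
\begin{equation}\label{eq:grow}
Q_t(\kappa e_\la)\ge\min\{1-1/L,\ Le_\la\}\qquad\text{for all large }t .
\end{equation}

We shall compare all step-like solutions with one increasing solution $u$, which serves as a clock.
Its main property is a Harnack inequality that holds in both directions of time.

\begin{lem}\label{lem:clock}
For every $\la\ge1$ there is a solution $u$, defined for $t\ge-1$ and nondecreasing in $t$, with $\frac12e_\la\le u(0)\le Ce_\la$ and $\sup u(0)<1$.
Moreover, $H=u^{[1]}-u$ is positive for $t\ge0$, and:
\begin{enumerate}
\item $H\le Cu$, and if $t,t'\ge0$ and $|z-z'|\le L$, then $H(z)\le C_LH(z')$ and $u(z)\le C_Lu(z')$;
\item $C_L^{-1}H(z)\le\dfrac{u^{[s']}(z)-u^{[s]}(z)}{s'-s}\le C_LH(z)$ for distinct $s,s'\in[-L,L]$ with $s,s'\ge-t$;
\item $u\le C_\eps H$ on the set $\{u\le1-\eps\}$, for every $\eps>0$.
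\end{enumerate}
\end{lem}

\begin{proof}
Let $g_0=e_\la/2$.
By \eqref{eq:grow}, $Q_Kg_0\ge g_0$ for some $K$.
Put $g=\sup_{0\le r\le K}Q_rg_0$.
For $0\le t\le K$ we have $Q_tg\ge\sup_{t\le r\le t+K}Q_rg_0\ge g$.
So $u(t)=Q_tg$ is nondecreasing.
On bounded time intervals, $g_0\le u\le Ce_\la$ and $1-u\ge c$.
We prove (1)--(3) for all times beyond some $t_0$, and then replace $u$ by a time shift.

By \eqref{eq:grow}, $u(k)-u(0)\ge ce_\la$ for some integer $k\ge 1$.
Hence $\sum_{j=1}^kH(j)=u(k+1)-u(1)\ge ce_\la$.
By the Harnack inequality, $H(t)\ge ce_\la$ for $t\in[k+1,k+4]$.

Put $J=u^{[2]}-u=H+H^{[1]}$.
The functions $H$ and $J$ solve \eqref{eq:lin} with matrices whose $i$-th rows differ by at most $C(\cM J)_i$.
Let $A=A_{t,t-3}$ be the kernel of the equation for $H$, and let $J_-=J(t-3)$.
By Lemma~\ref{lem:quad}, $J(t)\le AJ_-+C_0A(J_-^2)$.
We claim that for a small $\kappa>0$,
\begin{equation}\label{eq:HJ}
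H(t)\ge\kappa\big(J(t)+2C_0J(t)^2\big),\qquad t\ge k+1 .
\end{equation}
This holds on $[k+1,k+4]$.
If it holds at time $t-3$, then
\[
H(t)=AH(t-3)\ge\kappa\big(J(t)+C_0A(J_-^2)\big).
\]
This gives \eqref{eq:HJ} at the points $\xi$ where $A(J_-^2)\ge2J(t)^2$.
At any other point we use $J(t)\le CAJ_-$ and split the integral at distance $L$ from $x$.
By the Cauchy--Schwarz inequality and \eqref{eq:exp}, the far part is at most $J(t,\xi)/2$ if $L$ is a large constant.
In the near part, $J_-=H(t-3)+H(t-2)\le CH(t,\xi)$ by the Harnack inequality.
So $J(t,\xi)\le CH(t,\xi)$, with $C$ independent of $\kappa$.
As $J\le1$, this gives \eqref{eq:HJ} if $\kappa$ is small, and the claim is proved.

Thus $H(t+1)\le CH(t)$.
Together with the Harnack inequality, this yields the bound for $H$ in (1).
It also gives $H(t)\le CH(t-1)\le Cu(t)$.
Hence $u(t+1)\le Cu(t)$, and the bound for $u$ follows in the same way.

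For (2), let $0<h\le1$ and $D=u^{[h]}-u$.
By the Harnack inequality,
\[
c\int_0^hH(t-2+r)\,dr=c\int_1^2D(t-r)\,dr\le D(t)\le C\int_1^2D(t+r)\,dr=C\int_0^hH(t+1+r)\,dr .
\]
By (1), $D(t)$ is comparable to $hH(t)$, and (2) follows.

Finally, Lemma~\ref{lem:grow} gives $u^{[K]}\ge\min\{1-\eps/2,\,2u\}$ for some $K$.
On $\{u\le1-\eps\}$ this implies $\eps u/2\le u^{[K]}-u\le CH$, which is (3).
\end{proof}

The value of $\la$ is fixed in the proof of Lemma~\ref{lem:far} and depends only on the equation.
Let $v$ be a step-like solution.
Replacing $v$ by $v^{[1]}$, we may assume that $v(0)\ge c\1_{(-\infty,0]}$.
By Lemma~\ref{lem:grow}, $u$ and $v$ tend to $1$ uniformly on every half-line $(-\infty,y]$.

\begin{lem}\label{lem:upper}
There are $K$, $C$ and $\beta>0$ such that $v\le u^{[K]}+Ce^{-2\beta t}u$.
\end{lem}

\begin{proof}
Take $T$ from Lemma~\ref{lem:stable} with $\eps=1/8$.
Suppose that $v(t)\le(1+\eta)u(t+s)$, where $s\ge T$.
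Let $\tilde v$ be the solution that equals $\min\{1,(1+\eta)u(t+s)\}$ at time $t$.
Then $v\le\tilde v$, and for the kernel of $q^{\tilde v,u^{[s]}}$,
\[
(\tilde v-u^{[s]})(t+T)\le\eta\,A_{t+T,t}\,u^{[s]}(t).
\]
Where $u^{[s]}(t+T)$ is close enough to $1$, the right-hand side is at most $\eta/4$, by Lemma~\ref{lem:stable}.
Elsewhere it is at most $C\eta u^{[s]}(t+T)$.
By Lemma~\ref{lem:clock}(2),(3), this does not exceed $(u^{[s+C'\eta]}-u^{[s]})(t+T)$, provided that $\eta\le\eta_0:=1/C'$.
In both cases,
\[
v(t+T)\le(1+\eta/2)\,u(t+T+s+C'\eta).
\]
By \eqref{eq:grow}, the initial inequality holds with $t=0$, $\eta=\eta_0$ and a large $s$.
Iteration gives $v(nT)\le(1+2^{-n}\eta_0)u(nT+s+2)$.
Lemmas~\ref{lem:kernel}(1) and \ref{lem:clock}(1) cover the intermediate times.
\end{proof}

There is no global lower bound of this kind, because $v$ has a thinner tail than $u$.
We prove one at suitable points far ahead of the front.

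\begin{lem}\label{lem:far}
There are $k>0$ and points $z_l$ with $t_l\to\infty$, $x_l\to\infty$ and $u(z_l)\to0$, such that $v(z_l)\ge u^{[-k]}(z_l)$.
\end{lem}

\begin{proof}
Choose $C_0\ge1$ with $C_0^{-1}S_1g\le Q_1g\le C_0S_1g$ for all data $g$, and with $S_11\le C_0$.
Let $V$ be either $u$ or $v$.
By \eqref{eq:exp} with exponent $1$, there is $D>0$, depending only on the equation, such that $V(j,\xi)\le C(eC_0^2)^{-j}$ for $x\ge Dj$.
Put $w(j)=S_j\1_{(-\infty,0]}$.
There is $C_1\ge1$ such that $w(j,\xi)\ge C_1^{-j}$ for $x\le2(D+1)j$ and all integers $j\ge0$.
Separating the regions $x\le Dj$ and $x>Dj$, we get
\begin{equation}\label{eq:Vsq}
V(j)^2\le C_1^{\,j}\,w(\lceil j/2\rceil)+C(eC_0)^{-j}S_jV(0).
\end{equation}
Set $\omega=2\log(eC_0C_1)$ and $\la=\omega+\log C_1+1$.

Given $\xi$, let $n=n(\xi)$ maximize $e^{-\omega n}w(n,\xi)$ over the integers $n\ge0$.
A maximum exists because $w(n)\le C_0^n$.
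With $w_*=w(n,\xi)$ we have
\begin{equation}\label{eq:max}
w(j,\xi)\le e^{\omega(j-n)}w_*,\qquad j\ge0 .
\end{equation}
For large $x$ the maximum is at least $e^{-Cx}$, while $w(j,\xi)$ decays faster than any exponential for fixed $j$.
So $n\to\infty$ as $x\to\infty$.
Also $x>Dn$ for large $n$, since otherwise
\[
w_*\le C_0^n\le(C_0C_1)^nw(\lceil n/2\rceil,\xi)\le e^{\omega/2-n}w_* .
\]
Hence $u(n,\xi)\to0$ as $x\to\infty$.

We have $V(0)\le C\sum_{r\ge0}e^{-\la r}\1_{(-\infty,r]}\le C\sum_{r\ge0}e^{-\la r}C_1^rw(r)$.
By \eqref{eq:max}, $S_{n'}V(0)(\xi)\le Ce^{\omega(n'-n)}w_*$ for all $n'$.
Then \eqref{eq:Vsq} and \eqref{eq:max} give
\[
S_{n'-j}\big(V(j)^2\big)(\xi)\le C(eC_0)^{-j}e^{\omega(n'-n)}w_*,\qquad 0\le j\le n' .
\]
We sum the estimate of Lemma~\ref{lem:quad} over the unit time steps from $m$ to $n'$ and obtain
\[
\big|V(n',\xi)-S_{n'-m}V(m)(\xi)\big|\le C(eC_0)^{-m}e^{\omega(n'-n)}w_* .
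\]
For $V=u$, $m=0$ and $n'=n-k$ this gives $u(n-k,\xi)\le Ce^{-\omega k}w_*$.
For $V=v$ and $n'=n$ we use $v(m)\ge cC_0^{-m}w(m)$ and fix a large $m$.
This gives $v(n,\xi)\ge c'w_*$ with $c'>0$.
It remains to fix a large $k$ and let $x\to\infty$.
\end{proof}

\section{On a Markov chain and its relation to the time lag}

The \emph{lag} of $v$ at a point $z$ with $t>0$ is
\[
\tau(z)=\sup\{s\ge-t:\ u^{[s]}(z)\le v(z)\}\in[-\infty,\infty).
\]
If it is finite, then $v(z)=u^{[\tau(z)]}(z)$.
Put
\[
\Theta=u/H,\qquad \cD=\{z:\ \Theta(z)\le e^{\beta t}\}.
\]
By Lemma~\ref{lem:clock}, $\Theta$ is bounded on $\{u\le1-\eps\}$, and its values at nearby points are comparable.
By Lemmas~\ref{lem:clock} and~\ref{lem:upper}, for every $L$,
\begin{equation}\label{eq:tauup}
\tau(z')\le K+1\qquad\text{if }z\in\cD,\ |z-z'|\le 2L,\text{ and }t\text{ is large.}
\end{equation}

We write $z\to_Lz'$ if $0\le t-t'\le L$ and $|x-x'|\le L$.
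An \emph{$L$-path} is a finite sequence of such steps; it runs backward in time.
A \emph{curve} is a sequence $\gamma(n)$ of nonnegative integers, defined for large integers $n$.
A point $z$ is \emph{left of} $\gamma$ if $x<\gamma(\fl t)$.
The \emph{tubes} of $\gamma$ are the sets
\[
\Gamma_n^L=\big\{z:\ n-L\le t\le n+1,\ \operatorname{dist}\big(x,[\gamma(n),\gamma(n+1)]\big)\le L\big\},
\]
where $[\cdot,\cdot]$ denotes the segment between two numbers, in either order.

\begin{lem}\label{lem:cross}
If $z$ is left of $\gamma$, $z\to_Lz'$, and $z'$ is not left of $\gamma$, then $z'\in\Gamma^L_n$ for some $n\ge\fl{t'}$.
\end{lem}

\begin{proof}
If $x'\ge\gamma(\fl t)$, take $n=\fl t$.
Otherwise $x'$ lies between $\gamma(\fl{t'})$ and $\gamma(\fl t)$.
Hence it lies in $[\gamma(n),\gamma(n+1)]$ for some $n$ with $\fl{t'}\le n<\fl t$.
\end{proof}

The next proposition is the core of the proof.
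Starting from points of high (or low) lag, it builds a curve along which the lag stays high (or low), and which passes ahead of given points of the opposite kind.

\begin{prop}\label{prop:curve}
Fix a sign $\pm$, $a\in\R$ and $\eps\in(0,1)$, and put $\sigma=\pm(\tau-a)$.
Let $z_l$ and $z'_k$ be sequences whose times and positions tend to $+\infty$, with
\[
\sigma(z_l)\ge0,\quad\sup_lu(z_l)<1,\qquad\sigma(z'_k)\le-2\eps,\quad\inf_ku(z'_k)>0 .
\]
Assume that there is $M\ge1$ with the following property.
\begin{itemize}
\item[\rm(B)] For every $L$ there is $m$ such that, if $z$ is reached from some $z_l$ by an $L$-path in $\{\sigma\ge-\eps\}\cap\cD\cap\{t\ge m\}$, then $x\le Mt$, and $\sigma(z')\le M$ whenever $z\to_Lz'$.
\end{itemize}
Then there are a curve $\gamma$ with $\gamma(n)\le Cn$, a number $L_0$, and a subsequence of $(z_l)$ such that:
\begin{enumerate}
\item for every $L$, $\sigma>-2\eps$ on $\Gamma^L_n$ for all large $n$;
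\item infinitely many of the points $z'_k$ are left of $\gamma$;
\item for each large $n$, and all large $l$ in the subsequence, there is an $L_0$-path in $\{\sigma\ge-\eps\}$ from $z_l$ to a point with $n\le t\le n+L_0$ and $x\ge\gamma(n)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the chain.}
The parameters $T$, $\ell$ of the kernel $B$ will be chosen in Step~2.
Put $L_0=3T+\ell+R+3$.
Let $m$ be a large integer, and set
\[
\cA=\{\sigma\ge-\eps\}\cap\cD\cap\{t\ge m,\ x\ge0\}.
\]
Then $z_l\in\cA$ for large $l$.
We define a Markov chain $Y_0=z_l,Y_1,\dots$, which is stopped when it leaves $\cA$.
Put $\sigma^*=\max\{\sigma,-2\eps\}$ and $\tau^*=a\pm\sigma^*$.

Suppose that the chain is at $z\in\cA$.
Let $s=\tau(z)$, and let $B$ be the kernel of the matrix $q^{v,u^{[s]}}$.
By (B), $-2\eps\le\sigma^*\le M$ at $z$ and on the support of $B(z,\cdot)$.
On this support define
\[
h(z,z')=\frac{u^{[\tau^*(z')]}(z')-u^{[s]}(z')}{\tau^*(z')-s},
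\]
with $h(z,z')=H(z')$ if the denominator vanishes.
By Lemma~\ref{lem:clock}(2),
\begin{equation}\label{eq:h}
C_*^{-1}H(z')\le h(z,z')\le C_*H(z'),
\end{equation}
where $C_*$ does not depend on $T$ and $\ell$.
Let the transition probability $\Pi(z,dz')$ be proportional to $h(z,z')B(z,dz')$.

The function $w=v-u^{[s]}$ satisfies $Bw(z)=w(z)=0$, and
\[
\pm w(z')\le h(z,z')\big(\sigma^*(z')-\sigma^*(z)\big).
\]
Therefore $\sigma^*(Y_j)$ is a bounded submartingale.

By \eqref{eq:h} and Lemma~\ref{lem:clock}(1), $\Pi\ge cB\ge cB_0$, where $B_0$ is the translation-invariant kernel of the matrix $\delta G-\Lambda\,\mathrm{Id}$.
In particular, each step lasts at least $T$ with conditional probability at least $c$.
So the chain stops almost surely, and the expected number of its points in any unit time interval is bounded.

\smallskip
\emph{Step 2: the chain rarely goes far behind the front.}
We choose $T$ and $\ell$ so that, along the chain,
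\begin{equation}\label{eq:lyap}
\Pi\Theta\le\tfrac12\Theta+C .
\end{equation}
By \eqref{eq:h}, $\Pi\Theta\le C_*^2\,Bu/BH$.
Take $T$, $\ell$ from Lemma~\ref{lem:stable} with $(16C_*^2)^{-1}$ in place of $\eps$.
If $u(z)$ is close to $1$, then so are $u^{[1]}(z)$ and $v(z)=u^{[s]}(z)$, by monotonicity and the Harnack inequality for $1-u$.
In that case $B(z,\cdot)$ and the corresponding kernel $B'(z,\cdot)$ of $q^{u^{[1]},u}$ are both close to $\bar B(z,\cdot)$.
Since $B'H=H$, Lemma~\ref{lem:clock}(1) gives $BH(z)\ge H(z)/2$.
Also $Bu(z)\le(8C_*^2)^{-1}$.
Hence $\Pi\Theta(z)\le1/(4H(z))\le\Theta(z)/2$.
If $u(z)$ is not close to $1$, then $\Theta\le C$ on the support of $B(z,\cdot)$.
This proves \eqref{eq:lyap}.

Let $t(Y_j)$ be the time of $Y_j$.
Put $\chi_j=e^{-\beta'|t(Y_j)-n|}$, where $e^{2\beta'T}=3/2$.
Then $\chi_{j+1}\le\frac32\chi_j$, and $\E\sum_j\chi_j\le C$ by Step~1.
By \eqref{eq:lyap}, every partial sum $\Sigma$ of $\E\sum_j\chi_j\Theta(Y_j)$ satisfies $\Sigma\le\Theta(z_l)+\frac34\Sigma+C$.
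Therefore
\begin{equation}\label{eq:green}
\E\sum_{j:\ n\le t(Y_j)\le n+1}\Theta(Y_j)\le C,
\end{equation}
uniformly in $n$, $l$ and $m$.
The sum includes the point where the chain stops.

By Markov's inequality, \eqref{eq:green} has two consequences.
First, the chain leaves $\cD$ at a time $\ge m$ with probability at most $Ce^{-\beta m}$.
Second, let $n_0$ be an integer and suppose that $u(n_0,y,1)\ge1/2$.
On $[n,n+1]\times[y-L_0,y+L_0]$, $n\ge n_0$, we have $\Theta\ge c/H(n,y,1)$.
So the chain visits the strip $\{t\ge n_0,\ |x-y|\le L_0\}$ with probability at most
\begin{equation}\label{eq:strip}
C\sum_{n\ge n_0}H(n,y,1)=C\big(1-u(n_0,y,1)\big).
\end{equation}

\smallskip
\emph{Step 3: survival.}
Say that the chain \emph{survives} if it stops at a time less than $m$.
By optional stopping, it stops at a point of $\{\sigma\ge-\eps\}$ with probability at least $2p_0:=\eps/(M+\eps)$.
If it does so without surviving, then it has left $\cD$ or entered $\{x<0\}$ at a time $\ge m$.
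By Step~2, with $y=0$ and $n_0=m$, this has probability at most $p_0$ if $m$ is large.
Fix such an $m$.
Then the chain survives with probability at least $p_0$.

\smallskip
\emph{Step 4: encounters.}
Fix $L$.
Call a point $z\in\cA$ of the chain an \emph{encounter} if there is $z''$ with
\[
\sigma(z'')\le-2\eps,\qquad T+1\le t-t''\le L,\qquad|x-x''|\le L .
\]
We claim that the expected number of encounters is bounded uniformly in $l$.
By Step~1 it is enough to count those with large $t$.

Let $L'=L+2R+4$.
By Lemma~\ref{lem:upper}, $u^{[K]}-v\ge-Ce^{-2\beta t}u$ at time $t-L'-1$.
Add to $u^{[K]}-v$ the solution of the same linear equation that starts from $Ce^{-2\beta t}u$ at that time.
The sum is nonnegative.
Since $z\in\cD$, the added term is at most $CH(z)$ on the rectangle $[t-L',t]\times[x-L',x+L']$.
Since $\tau(z)$ is bounded, the sum is at most $CH(z)$ at $z$.
The Harnack inequality now gives $|u^{[K]}-v|\le CH(z)$ on $[t-L',t-1]\times[x-L',x+L']$.
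By Lemma~\ref{lem:clock}(2), the same bound holds for $v-u^{[a\mp2\eps]}$.
Hence $(v-u^{[a\mp2\eps]})/H(z)$ is H\"older continuous near $z''$, with uniform constants.
As $|u^{[a\mp\eps]}-u^{[a\mp2\eps]}|\ge cH(z)$ there, we conclude that $\sigma<-\eps$ on a disc of fixed radius around $z''$, at points of the same type as $z''$.

The kernel $B_0$ can reach this disc.
Indeed, a step that ends by exit can move by $+\ell$ or by $-\ell$, in any time less than $2T$.
A step without exit can last any time in $[T,2T]$ and end at any point of $(x-\ell,x+\ell)$, with any type.
By compactness there are $j_0$ and $c>0$ such that some power $B_0^j$, $j\le j_0$, gives the disc mass at least $c$.
So after each encounter the chain stops within $j_0$ steps, with conditional probability bounded below.
This proves the claim.

\smallskip
\emph{Step 5: the curve.}
On the event of survival, for $m\le n\le t_l-T-2$, let $\gamma_l(n)$ be the integer part of the position of the last point of the chain whose time is at least $n+T+2$.
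That time is at most $n+3T+2$.
Put $\gamma_l(n)=0$ for larger $n$.
By (B), $0\le\gamma_l(n)\le M(n+3T+2)$.
So the laws $\pi_l$ of $\gamma_l$, restricted to survival, live on a product of finite sets.
Along a subsequence they converge to a measure $\pi$ of mass at least $p_0$.

Every point of $[\gamma_l(n),\gamma_l(n+1)]$ is within distance $L_0$ of the position of a point of the chain whose time is in $[n+T+2,n+3T+3]$.
Hence, if the tube $\Gamma_n^L$ of $\gamma_l$ meets $\{\sigma\le-2\eps\}$, there is an encounter in this time interval, with $L+L_0$ in place of $L$.
The event that $\Gamma_n^L$ meets $\{\sigma\le-2\eps\}$ depends on two coordinates only.
By Step~4 and Fatou's lemma, the sum over $n$ of the $\pi$-measures of these events is finite.
Thus (1) holds for $\pi$-almost every $\gamma$.

By Lemma~\ref{lem:grow} there is $K'$ such that, with $n_k=\lceil t_k'+K'\rceil$ and for all $k$, the bound \eqref{eq:strip} for $y=x_k'$ and $n_0=n_k$ is at most $p_0/2$.
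For large $l$ the chain starts to the right of this strip.
If it avoids the strip, then $\gamma_l(n_k)>x'_k$.
Hence $\pi\{\gamma(n_k)>x'_k\}\ge p_0/2$ for all large $k$.
Therefore, with positive $\pi$-measure, $\gamma(n_k)>x_k'$ for infinitely many $k$.
Choose such a $\gamma$ that lies in the support of $\pi$ and satisfies (1).

Suppose that $\gamma(n_k)>x_k'$ but $z'_k$ is not left of $\gamma$.
Then $x_k'\in[\gamma(n),\gamma(n+1)]$ for some $n$ with $\fl{t_k'}\le n<n_k$, so $z'_k\in\Gamma_n^{K'+2}$.
By (1) this is impossible for large $k$, which proves (2).
Finally, since $\gamma$ is in the support of $\pi$, the event $\gamma_l(n)=\gamma(n)$ has positive $\pi_l$-measure for large $l$ in the subsequence.
The chain itself then provides the path in (3).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We show that every step-like solution $v$ satisfies, for some $\tau_\infty\in\R$,
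\begin{equation}\label{eq:goal}
\lim_{t\to\infty}\|v(t)-u(t+\tau_\infty)\|_\infty=0 .
\end{equation}
This implies statement~1.
Call $(z_l)$ a \emph{front sequence} if $t_l\to\infty$ and $u(z_l)$ stays away from $0$ and $1$.
Then $x_l\to\infty$, and $\limsup\tau(z_l)\le K+1$ by \eqref{eq:tauup}.

\medskip
\emph{Curves of high lag.}
By \eqref{eq:exp} with exponent $\la+1$, we have $v(t,\xi)<u(0,\xi)$ if $t\ge1$ and $x>Mt$, for a large $M$.
So $\tau=-\infty$ there.
Together with \eqref{eq:tauup}, this shows that (B) always holds for the sign $+$.

Let $\gamma^+$ be any curve given by Proposition~\ref{prop:curve} with this sign.
We claim that for some $M'$,
\begin{equation}\label{eq:taulow}
\tau(z)\ge-M'\qquad\text{if $z$ is left of $\gamma^+$ and $t$ is large.}
\end{equation}
Choose an integer $m\ge2\eps-a$ such that $\tau>a-2\eps$ on $\Gamma_n^{R+1}$ for $n\ge m$.
Choose $\kappa\in(0,1/2]$ such that $v(m,\xi)\ge\kappa$ for $x\le\gamma^+(m)$.
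The solution $\underline u(t)=Q_{t-m}(\kappa e_\la)$ satisfies $\underline u\le u^{[-m]}\le u^{[a-2\eps]}$.
So $\underline u\le v$ on the tubes, and also at time $m$ to the left of $\gamma^+$.
The process in \eqref{eq:FK} has jumps of size at most $R$, so it cannot pass $\gamma^+$ without entering these tubes.
We stop it when it enters them or reaches time $m$, and get $\underline u\le v$ to the left of $\gamma^+$.
By \eqref{eq:grow}, $\underline u(M')\ge u(0)$ for some $M'$.
This proves \eqref{eq:taulow}.

\medskip
\emph{The lag is bounded along front sequences.}
Suppose that $\tau(z'_k)\to-\infty$ along a front sequence.
Apply Proposition~\ref{prop:curve} with the sign $+$, this sequence, and the points $z_l$ of Lemma~\ref{lem:far}, at which $\tau$ is bounded below.
Infinitely many $z_k'$ are left of the resulting curve.
This contradicts \eqref{eq:taulow}.

\medskip
\emph{The lag does not oscillate.}
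Suppose that there are front sequences with $\tau(z_l)\ge a^+$ and $\tau(z_k')\le a^-$, where $a^+-a^->4\eps$ and $0<\eps<1$.
Proposition~\ref{prop:curve}, with the sign $+$ and $a=a^+$, gives a curve $\gamma^+$ and a subsequence of $(z_l)$.
We keep only this subsequence, and only those $z_k'$ that are left of $\gamma^+$.

Now exchange the roles of the two sequences, and take the sign $-$ and $a=a^-$.
We check (B).
For every $L$, at large times, the tubes $\Gamma_n^L$ of $\gamma^+$ do not meet $\{\tau\le a^-+\eps\}$.
By Lemma~\ref{lem:cross}, an $L$-path from $z_k'$ in this set stays left of $\gamma^+$, hence in a region $\{x\le Ct\}$.
One more step ends either left of $\gamma^+$ or in a tube.
There $\tau\ge\min\{-M',a^+-2\eps\}$, by \eqref{eq:taulow}.
So (B) holds.
We obtain a curve $\gamma^-$ that has infinitely many of the points $z_l$ on its left.

Let $L_0$ be the larger of the two constants from Proposition~\ref{prop:curve}, and let $L\ge L_0$.
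For large $n$, take a path from Proposition~\ref{prop:curve}(3) for $\gamma^+$ that starts at a point $z_l$ left of $\gamma^-$.
Along it $\tau\ge a^+-\eps$, so it avoids the tubes $\Gamma^L_j$, $j\ge n$, of $\gamma^-$.
By Lemma~\ref{lem:cross} it stays left of $\gamma^-$, at distance at least $L$.
The same argument applies to the paths for $\gamma^-$, which start left of $\gamma^+$.
Hence, for all large $n$,
\[
\gamma^+(n)\le\max_{n\le j\le n+L_0}\gamma^-(j)-L,\qquad
\gamma^-(n)\le\max_{n\le j\le n+L_0}\gamma^+(j)-L .
\]
Iterating $r$ times, we find $n_r\le n+2rL_0$ with $\gamma^+(n_r)\ge2rL$.
As $L$ is arbitrary, this contradicts $\gamma^+(n)\le Cn$.
Therefore $\tau$ has one and the same finite limit $\tau_\infty$ along all front sequences.

\medskip
\emph{Uniform convergence.}
To prove \eqref{eq:goal}, take points $z_l$ with $t_l\to\infty$ such that $u(z_l)$ converges.
If the limit is in $(0,1)$, then $(v-u^{[\tau_\infty]})(z_l)\to0$ by Lemma~\ref{lem:clock}(2).
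If it is $0$, both terms tend to $0$, by Lemmas~\ref{lem:clock}(1) and~\ref{lem:upper}.

Let the limit be $1$.
Then $u^{[\tau_\infty]}(z_l)\to1$ by the Harnack inequality for $1-u$.
If $x_l$ is bounded above, then $v(z_l)\to1$ as well.
If $x_l\to\infty$, let $t_l'$ be the time at which $u(\cdot,\xi_l)=1/2$.
Then $(t_l',\xi_l)$ is a front sequence, so $v(t_l',\xi_l)\ge c$.
Also $t_l-t_l'\to\infty$, again by the Harnack inequality for $1-u$.
Lemma~\ref{lem:grow} gives $v(z_l)\to1$.
This proves \eqref{eq:goal}, and with it statement~1.

\medskip
\emph{Periodic media: limit waves.}
Let $F$ be $p$-periodic.
Both $v(t,x)$ and $v(t,x+p)$ are step-like solutions.
By \eqref{eq:goal} there is $\varrho\in\R$ such that
\begin{equation}\label{eq:per}
\|u(t+\varrho,\cdot+p)-u(t,\cdot)\|_\infty\to0 .
\end{equation}
For large $k$, let $T_k$ be the time at which $u(\cdot,kp,1)=1/2$.
By \eqref{eq:per} and Lemma~\ref{lem:clock}(2),(3), $T_{k+1}-T_k\to\varrho$.
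By \eqref{eq:exp}, $T_k\ge ck$, so $\varrho>0$.
Put $c_*=p/\varrho$.

By Lemma~\ref{lem:grow}, for each $\eps>0$ there is $K'$ such that, on $[kp,(k+1)p]$,
\begin{equation}\label{eq:width}
u\le\eps\ \text{ before time }T_k-K',\qquad u\ge1-\eps\ \text{ after time }T_k+K' .
\end{equation}
The functions $u(T_k+t,kp+x)$ are locally equicontinuous.
Each of their limits $U$ is a solution for all $t\in\R$ and satisfies $U(t+\varrho,x+p)=U(t,x)$.
It increases in $t$ from $0$ to $1$ and has properties (1)--(3) of Lemma~\ref{lem:clock}.
Call any solution with these properties a \emph{wave}.

\medskip
\emph{Any two waves $U$, $V$ differ by a time shift.}
Put $\zeta=x-c_*t$ and $\Sigma_n=\{n\le\zeta\le n+R+1\}$.
These strips are compact modulo the period $(\varrho,p)$.
We first show:
\begin{equation}\label{eq:slide}
\text{if }V\le U\text{ on }\Sigma_n,\text{ then }V\le U\text{ on }\{\zeta\le n\}.
\end{equation}
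Choose $n_0<n$ so that $U$ and $V$ are very close to $1$ on $\{\zeta\le n_0\}$.
By \eqref{A3}, for some $T$ and all $s\ge0$, the paths in \eqref{eq:FK} for $q^{V,U^{[s]}}$ that remain in this set during time $T$ have total weight at most $1/2$.
Consequently, if $V\le U^{[s]}$ on $\{n_0\le\zeta\le n+R+1\}$, then $V\le U^{[s]}$ on $\{\zeta\le n+R+1\}$.
This is the case for large $s$.
Let $s_*\ge0$ be the least such $s$, and suppose that $s_*>0$.
Then $V<U^{[s_*]}$ on $\Sigma_n$.
By \eqref{eq:FK}, the inequality is strict on $\{\zeta\le n\}$ too.
By compactness $s_*$ can be decreased, which is a contradiction.
This proves \eqref{eq:slide}.

Define $\tau$ now by $V(z)=U^{[\tau(z)]}(z)$.
We apply \eqref{eq:slide} to time shifts of the two waves, in both orders.
It follows that $\sup_{\Sigma_n}\tau$ increases to $\sup\tau$, and $\inf_{\Sigma_n}\tau$ decreases to $\inf\tau$.

The oscillation of $\tau$ on $\Sigma_n$ stays bounded as $n\to\infty$.
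Indeed, if $V=U^{[s]}$ at a point of $\Sigma_n$, then $V$ and $U^{[s]}$ are small and comparable on $\Sigma_n$, by Lemma~\ref{lem:clock}(1).
By Lemma~\ref{lem:clock}(2),(3), a wave grows in time at a positive exponential rate while it is below $1/2$.
So $U^{[s-C]}\le V\le U^{[s+C]}$ on $\Sigma_n$.

Hence $s=\sup\tau$ is finite.
The nonnegative function $U^{[s]}-V$ solves \eqref{eq:lin}.
At a point where $\tau$ attains its maximum over $\Sigma_n$, it is $o(U^{[1]}-U)$ as $n\to\infty$.
By the Harnack inequality and periodicity, the same holds uniformly on $\Sigma_n$.
Thus $\inf_{\Sigma_n}\tau\to s$, and $\tau$ is constant.

\medskip
\emph{Conclusion.}
All limits of $u(T_k+t,kp+x)$ equal $1/2$ at $(0,0,1)$, so they coincide with a single wave $U$.
By \eqref{eq:width}, the convergence is uniform in $x\in\R$ for bounded $t$.
Put $\theta(t)=t-T_k+k\varrho$ for $T_k\le t<T_{k+1}$.
Then $\|u(t)-U(\theta(t))\|_\infty\to0$, $\theta(t)=t+o(t)$, and $\theta(t+s)-\theta(t)\to s$ for each $s$.
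With \eqref{eq:goal} this gives \eqref{eq:stab}.

A solution that tends to $1$ as $x-c't\to-\infty$ lies above a step-like solution.
By \eqref{eq:stab}, the latter tends to $1$ along $x=c''t$ for every $c''<c_*$.
So, if the former tends to $0$ as $x-c't\to+\infty$, then $c'\ge c_*$.
This proves statement~2.

If $F$ does not depend on $x$, then $U(t,x+y)$ is a wave for every $y$.
Hence it equals $U(t+s(y),x)$ for some $s(y)$.
The function $s$ is continuous and additive, with $s(p)=-\varrho$.
So $s(y)=-y/c_*$, which proves statement~3.\qed

\appendix
\section{Proofs of Lemma~\ref{lem:kernel} and Proposition~\ref{prop:ex}}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
By \eqref{eq:FK},
\[
e^{-\Lambda t}e^{t(\cL+\delta G)}\le A_{s+t,s}\le e^{\Lambda t}e^{t(\cL+\Lambda G)} .
\]
The $(i,j)$ entry of $e^{t(\cL+\kappa G)}$ equals $\sum_\alpha\kappa^{|\alpha|}K_\alpha(t)$.
The sum runs over the walks $\alpha$ from $i$ to $j$ in the graph, and $|\alpha|$ is the number of steps.
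The operators $\cL_k$ commute.
So, if $\alpha$ visits the vertex $k$ exactly $n_k$ times,
\[
K_\alpha(t)=\int\prod_{k:\,n_k\ge1}\frac{t_k^{\,n_k-1}}{(n_k-1)!}\,e^{t_k\cL_k},
\]
where the integral is over the simplex $\sum t_k=t$.

Cut $\alpha$ at the first visit to each vertex, and erase the loops in each piece.
This gives a walk $\alpha'$ with the same ends, the same set of vertices, at most $N^2$ steps, and $n_k'\le n_k$.
For $t\le L$,
\[
K_\alpha(t)\le\frac{CL^{|\alpha|}}{\prod_k(n_k-1)!}\,K_{\alpha'}(t).
\]
There are at most $N^n$ walks with $n$ steps, and for each of them $\max_kn_k>n/N$.
Hence, for every $\kappa>0$, the kernel $e^{t(\cL+\kappa G)}$ is comparable to the sum of the $K_{\alpha'}(t)$ with $|\alpha'|\le N^2$.
This gives the first part of (1).
The second part follows because the entries of $\int_0^tP_{t-r}GP_r\,dr$ are $\sum_\alpha|\alpha|K_\alpha(t)\le\sum_\alpha2^{|\alpha|}K_\alpha(t)$.

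For (2), by (1) it suffices to show that $P_1(\xi,\cdot)\le CP_{1+2r}(\xi',\cdot)$, where $2r=t'-t$.
Given the walk, the times spent at its vertices, and the jumps, the displacement under $P_1$ is Gaussian.
Its variance lies in a compact subset of $(0,\infty)$, and its mean is the sum of the jumps up to a bounded term.
Stretch all these times by the factor $1+r$, keeping the walk and the jumps.
The weight of the configuration decreases by at most a bounded factor, and the variance is multiplied by $1+r$.
A Gaussian density is bounded by a constant times any boundedly shifted Gaussian density whose variance is larger by this factor.
Hence $P_1((x,i),\cdot)\le CP_{1+r}((y,i),\cdot)$ for $|y-x|\le1$.
It remains to integrate in $y$ against $P_r(\xi',\cdot)$, which gives these points mass at least $c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
If $F\ge F^0$, then $F'(x,0)\ge(F^0)'(0)$ and $F'(x,1)\le(F^0)'(1)$ entrywise.
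By comparison, it is enough to treat $F=F^0$.
Condition \eqref{A3} follows from the sign of the principal eigenvalue of $F'(1)$.

Let $r_0>0$ be the principal eigenvalue of $F'(0)$, and let $\mathbf e$ be a positive eigenvector.
For small $\kappa>0$, the solution issued from $\kappa\mathbf e$ increases to a nonzero zero of $F$, hence to $1$.
This gives \eqref{A4}.

After conjugation by $\mathbf e$, $e^{-r_0t}S_t$ is the semigroup of a process that moves with the generator $\cL_i$ while an irreducible finite Markov chain is in the state $i$.
By the law of large numbers this process has a deterministic velocity, which is zero if all $\cL_i$ are centered.
Subtract it from all $\mu_i$.
Then, for every $\eps>0$ and all large $T$,
\[
S_T\1_{[x-\eps T,\,x+\eps T]}(x,i)\ge ce^{r_0T}.
\]
Let $I$ be a unit interval containing $x$, and let $k=\lceil\eps T\rceil$.
By the lower bound on the density of $S_1$, we have $\1_{[x-\eps T,\,x+\eps T]}\le C^kS_k\1_I$, with $C$ independent of $\eps$.
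Hence $S_{T+k}\1_I\ge cC^{-k}e^{r_0T}$ on $I$.
For small $\eps$ and large $T$ this gives \eqref{A2}.
\end{proof}

\end{document}
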